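# Contact classification of lens spaces and generic rigidity of toric contact quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a good toric contact manifold with torsion first Chern class, the homotopy classes of the one-dimensional torus orbits, counted with multiplicity, are invariants of the contact structure. This classifies the standard contact lens spaces of every order and dimension, and all unitary spherical space forms. For these spaces the symplectization is already a complete invariant. We also prove that almost all prime-order quotients of a simply connected Gorenstein toric contact manifold are determined, as toric manifolds, by their contact structure.

## 1. Introduction

Contact manifolds are closed, co-oriented and of dimension $2n+1\ge3$. Contactomorphisms preserve co-orientations. *Toric* means good toric, with strictly convex moment cone, as in [AMM1]. A toric contact manifold is *Gorenstein* if $c_1(\xi)=0$, and *$\mathbb Q$-Gorenstein* if $c_1(\xi)$ is torsion.

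### Previous results

Abreu, Macarini and Moreira [AMM1] computed the Conley–Zehnder indices of the non-contractible toric Reeb orbits of a Gorenstein toric contact manifold. The *contact Betti number* $cb^c_j$ is the number of closed orbits of degree $j$ in the class $c\in\pi_1$, for a non-degenerate toric contact form. The index formula was extended to the $\mathbb Q$-Gorenstein case in [AMM2]; see also [ALM] for lens spaces. The best results we know of are the following.

* **Invariance.** The numbers $cb_j^c$ are contact invariants if some non-degenerate toric form has all its contractible orbits in degree greater than $1$. Their sums over $c$ are also invariants when there is a crepant toric filling [AMM1]. Hypotheses of this kind remain in [AMM2, AMR, AM3]. Under such hypotheses the *number* of simple closed orbits is an invariant [AM3].
* **Lens spaces.** For lens spaces of *prime* order, an orientation preserving diffeomorphism is homotopic to a contactomorphism if and only if it preserves the total Chern class [AMM1, Appendix A]. In dimension three the classification for all orders follows from [Gi, Ho].
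* **Rigidity.** Abreu, Macarini and Rocha-Neves [AMR] ask to what extent contact invariants determine a Gorenstein toric contact manifold. They prove rigidity for certain prequantizations, and show that the total contact Betti numbers do not suffice in general. Distinct toric manifolds can also be contactomorphic [BP].

### Notation

Let $M$ be $\mathbb Q$-Gorenstein toric, with torus $T=\mathfrak t/N$. Let $\nu_1,\dots,\nu_d\in N$ be the primitive inward normals of its moment cone, and let $N_0\subset N$ be their span. Then $\pi_1(M)=N/N_0$ is cyclic [L2, AMM1]. Let $p$ be its order.

There is a linear form $h$ on $\mathfrak t$ with $h(\nu_i)=1$ for all $i$ [AMM2, §3]. Let $D=\operatorname{conv}(\nu_1,\dots,\nu_d)\subset\{h=1\}$. Each facet $F$ of $D$ determines:

* a one-dimensional $T$-orbit $\gamma_F$, oriented by any toric Reeb flow;
* a primitive $w_F\in N_0^*$ that vanishes on $F$ and is non-negative on $D$.

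Let $V$ be $n!$ times the volume of $D$, measured with the lattice $N_0\cap\ker h$. Let $\kappa$ be the index in $N_0^*$ of the subgroup generated by $h$ and the $w_F$. Both $V$ and $\kappa$ depend only on the toric universal cover of $M$.

### New results

**Theorem A.** *Let $f:M\to M'$ be a contactomorphism of $\mathbb Q$-Gorenstein toric contact manifolds, not assumed equivariant.*

1. *$cb_j^c(M)=cb_j^{f_*c}(M')$ for all $j\in\mathbb Q$ and $c\in\pi_1(M)$.*
2. *There is a bijection $F\mapsto F'$ between the facets of $D$ and of $D'$ such that $f_*[\gamma_F]=[\gamma_{F'}]$.*

Part (1) removes the filling and index hypotheses. It is a short consequence of Pardon's construction of contact homology [P]; compare [Ch]. Part (2) is the main point.

**Theorem B.** *Let $G,G'\subset U(n+1)$ be finite groups acting freely on $S^{2n+1}$, and let $\vartheta:G\to G'$ be an isomorphism. The following are equivalent.*

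1. *There is a $\vartheta$-equivariant contactomorphism of the standard sphere $S^{2n+1}$.*
2. *There is a $\vartheta$-equivariant symplectomorphism of $\mathbb C^{n+1}\setminus\{0\}$.*
3. *$\vartheta$ is conjugation by an element of $U(n+1)$.*

*Every contactomorphism $S^{2n+1}/G\to S^{2n+1}/G'$ is homotopic to one induced by a unitary map.*

In particular, for every $p$ and $n$, the lens spaces $L_p(\ell_0,\dots,\ell_n)$ and $L_p(\ell'_0,\dots,\ell'_n)$ are contactomorphic if and only if
$$\ell'_{\sigma(i)}\equiv k\ell_i \pmod p\quad\text{for some permutation }\sigma\text{ and some unit }k.$$
The same condition is equivalent to their symplectizations being symplectomorphic. For general contact manifolds the symplectization does not even determine the diffeomorphism type [Co].

Call $M$ *contact rigid* if every toric contact manifold contactomorphic to $M$ is isomorphic to $M$ as a toric contact manifold.

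**Theorem C.** *Let $M$ be $\mathbb Q$-Gorenstein toric, and assume that*
$$\text{every }\chi\in N^*\text{ with }\max_i|\chi(\nu_i)|\le V^{n+2}\text{ is a multiple of }h.\tag{$*$}$$
*Then every toric contact manifold contactomorphic to $M$ has the same toric universal cover as $M$, up to isomorphism. If moreover $\dim M\le5$ or $\gcd(p,\kappa)=1$, then $M$ is contact rigid.*

For Gorenstein $M$, condition $(*)$ holds as soon as the lattice width of $D$ with respect to $N$ exceeds $2V^{n+2}$.

**Corollary.** *Let $\widetilde M$ be a simply connected Gorenstein toric contact manifold with torus $\widetilde T$. There is a constant $K$ such that, for every prime $p$, all but a proportion at most $K/p$ of the subgroups $\Gamma\subset\widetilde T$ of order $p$ act freely with contact rigid quotient. The same holds among the subgroups of the kernel of the character $h$, which give the Gorenstein quotients.*

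The last result shows that neither Chern classes nor almost contact structures can give Theorem B.

**Theorem D.**

1. *For every $m\ge1$ there is a lens space of dimension $16m-1$ and order $15$ carrying $m+1$ Gorenstein toric contact structures with the following properties. They are homotopic as almost contact structures, and they become isotopic on every non-trivial connected cover. No two are contactomorphic.*
2. *For a given order $p\ge2$, the Chern class criterion of [AMM1] holds in all dimensions if and only if $p$ is a prime or twice an odd prime.*

To prove Theorem A(2), regard the multiplicities of the classes $[\gamma_F]$ as a function on the generators of $\pi_1$. Reidemeister torsion determines its even part, as in the classical work of Franz [Fr, Mi]. The second term in the asymptotics of the contact Betti numbers determines its odd part. That step uses the non-vanishing of generalized Bernoulli numbers, as does the terminal lemma of Morrison and Stevens [MS].

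## 2. Toric Reeb orbits

We recall some standard facts [L1, L2, AM1]. Stabilizers in $T$ are subtori, spanned by the vertices of a proper (possibly empty) face of $D$. The $n$ vertices of a facet $F$ are part of a basis of $N$. The corresponding subtorus is the stabilizer of the points $x\in\gamma_F$. It acts on $\xi_x\cong\mathbb C^n$ with weights dual to these vertices. The isomorphism $N/N_0\cong\pi_1(M)$ is induced by the orbit map.

Complete the vertices of $F$ to a basis of $N$ by a vector $\eta_F$ with $w_F(\eta_F)>0$. Then $[\gamma_F]=\eta_F+N_0$. The vertices of $F$ together with $p\eta_F$ form a basis of $N_0$, so $w_F(\eta_F)=1/p$.

Every element of $N_0^*$ defines a character $\pi_1(M)\to\mathbb Q/\mathbb Z$, denoted by the same letter. This character is trivial exactly when the element lies in $N^*$. The character $w_F$ is injective, and it determines and is determined by $[\gamma_F]$, through
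$$w_F([\gamma_F])=1/p.\tag{1}$$

For $x\in D$, the pyramid with base $F$ and apex $x$ has volume $w_F(x)/n!$. These pyramids subdivide $D$, so
$$\sum_F w_F=Vh.\tag{2}$$

Fix $R$ in the interior of the cone over $D$, with rationally independent coordinates in a basis of $N$. It generates the Reeb flow of a $T$-invariant contact form $\alpha$. The subgroup generated by $R$ is dense in $T$, so the simple closed Reeb orbits are exactly the $\gamma_F$. Let $r$ be their number.

Choose a $T$-invariant compatible complex structure on $\xi$, an integer $q\geq1$ with $qc_1(\xi)=0$, and a trivialization of $(\Lambda^n_{\mathbb C}\xi)^{\otimes q}$. The trivialization is unique up to homotopy because $H^1(M;\mathbb Z)=0$. For a closed orbit $\gamma$ and a unitary frame $\tau$ of $\xi$ along it, put
$$\mu(\gamma)=\mu_{CZ}^\tau(\gamma)+\tfrac2q\operatorname{wind}\big((\det\tau)^{\otimes q}\big)\in\mathbb Q .$$
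This does not depend on the choices. The *degree* of $\gamma$ is $|\gamma|=\mu(\gamma)+n-2$.

Write $((x))=x-\lfloor x\rfloor-\frac12$ for $x\notin\mathbb Z$. The next lemma is the index formula of [AMM1, AMM2], in the form we need.

**Lemma 1.** *For each $F$ there are irrational numbers $\theta_1,\dots,\theta_n$ such that, for all $k\ge1$,*
$$\mu(\gamma_F^k)=k\Delta_F-2\sum_{i=1}^n((k\theta_i)),\qquad \Delta_F=\frac{2h(R)}{p\,w_F(R)}>0 .$$
*For every closed orbit $\gamma$, the linearized return map $P_\gamma$ satisfies $\det(I-P_\gamma)>0$, and*
$$\mu(\gamma)\equiv n+2h([\gamma])\pmod{2\mathbb Z}.\tag{3}$$

*Proof.* For $\lambda\in N$, use the action to transport a unitary frame of $\xi_x$ around the loop $t\mapsto\exp(t\lambda)x$, $0\le t\le1$. Take $1/q$ times the winding number of the $q$-th power of its determinant. This number is independent of $x$ and of the frame, and it is additive in $\lambda$. For $\lambda=\nu_i$ it equals $1$, as one sees by taking $x\in\gamma_F$ with $\nu_i\in F$. Hence it equals $h(\lambda)$ for all $\lambda\in N$.

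Number the vertices of $F$ as $\nu_1,\dots,\nu_n$ and write $R=\sum b_i\nu_i+b\eta_F$. Then $b=p\,w_F(R)$, the period of $\gamma_F$ is $1/b$, and each $\theta_i=b_i/b$ is irrational. In the frame transported by $\eta_F$, the linearized flow rotates the $i$-th coordinate by the angle $2\pi b_it$. Therefore
$$\mu(\gamma_F^k)=\sum_i\big(2\lfloor k\theta_i\rfloor+1\big)+2k\,h(\eta_F).$$
This gives (3). It also gives the first formula, because $\sum\theta_i+h(\eta_F)=h(R)/b$. The return map is a direct sum of irrational rotations, so $\det(I-P_\gamma)>0$. ∎

For $c\in\pi_1(M)$ and $s>0$ define
$$Z_c(s)=\sum_{[\gamma]=c}e^{-s\mu(\gamma)}=\sum_j cb_j^c\,e^{-s(j-n+2)} .$$
The first sum runs over all closed orbits in the class $c$, simple or not.

**Proposition 2.** *As $s\to0^+$,*
$$Z_0(s)=\frac V{2s}-\frac r2+o(1),\qquad Z_c(s)=\frac V{2s}-\sum_F((w_F(c)))+o(1)\quad(c\ne0).$$

*Proof.* Fix $F$, and let $m\in\{1,\dots,p\}$ satisfy $w_F(c)\equiv m/p$. By (1), the iterates of $\gamma_F$ in the class $c$ are those with $k=m+pj$, $j\ge0$. Put $a_j=2\sum_i(((m+pj)\theta_i))$. This sequence is bounded, so by Lemma 1 these iterates contribute
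$$\sum_{j\ge0}e^{-s(m+pj)\Delta_F}\big(1+sa_j+O(s^2)\big),$$
with the error uniform in $j$.

The term $1$ contributes
$$\frac{e^{-sm\Delta_F}}{1-e^{-sp\Delta_F}}=\frac1{sp\Delta_F}+\frac12-\frac mp+O(s).$$
Each $p\theta_i$ is irrational, so by Weyl's equidistribution theorem the Cesàro means of $(a_j)$ tend to $0$. Hence so do its Abel means, and the term $sa_j$ contributes $o(1)$. The error term contributes $O(s)$.

Now sum over $F$. By (2),
$$\sum_F\frac1{p\Delta_F}=\sum_F\frac{w_F(R)}{2h(R)}=\frac V2 .$$
Finally, $\frac12-\frac mp$ equals $-\frac12$ if $c=0$, and $-((w_F(c)))$ otherwise. ∎

The leading term is a form of the known mean Euler characteristic formula [GK, AM2]. The constant term for $c=0$ is closely related to the orbit count in [AM3]. We will mainly use the constant terms for $c\neq0$.

## 3. Invariance of the contact Betti numbers

We use the following results of Pardon [P, Theorem 1.1 and §§1.2–1.7].

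* For any non-degenerate contact form, the contact homology $CH(M,\xi)$ is the homology of the free supercommutative $\mathbb Q$-algebra on the good closed orbits, with respect to an odd differential. An orbit is even when $\det(I-P_\gamma)>0$.
* An exact symplectic cobordism $W$ induces a unital algebra map $\Phi_W$ from the contact homology of its positive end to that of its negative end. This map depends only on the deformation class of $W$, respects composition, and is an isomorphism for trivial cobordisms.
* A monomial $\gamma_1\cdots\gamma_l$ occurs in the image of a generator $\gamma$ only if there is a non-empty compactified moduli space of genus zero curves of index $0$, with positive end $\gamma$ and negative ends $\gamma_1,\dots,\gamma_l$.

Call an exact cobordism $W$ between $M$ and $M'$ an *equivalence* if both boundary inclusions are homotopy equivalences and $\Phi_W$ is an isomorphism. An equivalence identifies the two fundamental groups. A contactomorphism $f$ gives an equivalence, namely a trivial cobordism, for which this identification is $f_*$.

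**Proposition 3.** *Let $M$ and $M'$ be $\mathbb Q$-Gorenstein toric contact manifolds joined by an equivalence. Then $cb_j^c(M)=cb_j^c(M')$ for all $j$ and $c$. Consequently $V=V'$, $r=r'$, the characters $h$ and $h'$ of $\pi_1$ agree, and*
$$\sum_F((w_F(c)))=\sum_{F'}((w_{F'}(c)))\qquad\text{for all }c\ne0.\tag{4}$$

*Proof.* By Lemma 1 all orbits are even, hence good, and the differential vanishes. So $CH(M)$ is the polynomial algebra $\mathbb Q[x_\gamma]$ on all closed orbits. Grade it by $\mathbb Q\times\pi_1$, giving $x_\gamma$ the bidegree $(|\gamma|,[\gamma])$. Do the same for $M'$, which we may take to be the negative end.

The map $\Phi_W$ preserves bidegrees. For the second component, this is because a curve in $W$ is a homology between its ends, and $H_1(W)=\pi_1$. For the first, note that a power of the determinant line bundle of $W$ is trivial. By uniqueness, a trivialization of it computes $\mu$ at both ends. So the index of a curve is $|\gamma|-\sum|\gamma_i|$.

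Let $\varepsilon':CH(M')\to\mathbb Q$ be the algebra map sending all generators to $0$, and put $\varepsilon=\varepsilon'\circ\Phi_W$. Then $\varepsilon(x_\gamma)=0$ unless $x_\gamma$ has bidegree $(0,0)$. Thus the elements $x_\gamma-\varepsilon(x_\gamma)$ are homogeneous, of the same bidegree as $x_\gamma$. They generate the ideal $\mathfrak m=\ker\varepsilon$, and their classes form a basis of $\mathfrak m/\mathfrak m^2$. With $\mathfrak m'=\ker\varepsilon'$, the map $\Phi_W$ induces a bigraded isomorphism
$$\mathfrak m/\mathfrak m^2\cong\mathfrak m'/\mathfrak m'^2 .$$
So the contact Betti numbers agree.

The equality $h=h'$ on $\pi_1$ follows from (3), since every class contains a closed orbit. The other statements follow from Proposition 2. ∎

This proves Theorem A(1).

## 4. Proof of Theorem A(2)

If $p=1$, the statement is the equality $r=r'$. So assume $p\ge2$.

Let $M$ and $M'$ be joined by an equivalence, and identify their common fundamental group with $\mathbb Z/p$. Write $w_F(1)=a_F/p$ with $a_F\in(\mathbb Z/p)^\times$. By (1), $[\gamma_F]=a_F^{-1}$. For a unit $a$ put
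$$e(a)=\#\{F:a_F=a\}-\#\{F':a_{F'}=a\}.$$
We must show that $e=0$ when the equivalence comes from a contactomorphism.

**Lemma 4.** *For any equivalence, $e(-a)=e(a)$ for all $a$.*

*Proof.* It suffices to show that $\sum_a e(a)\psi(a)=0$ for every character $\psi$ of $(\mathbb Z/p)^\times$ with $\psi(-1)=-1$. Such a $\psi$ is induced by an odd primitive Dirichlet character $\psi_0$ of some conductor $u\mid p$, with $u\ge3$.

For $b\in(\mathbb Z/u)^\times$, equation (4) with $c=bp/u$ reads
$$\sum_ae(a)\,((ab/u))=0 .$$
Multiply by $\overline{\psi_0}(b)$ and sum over $b$. After substituting $b\mapsto a^{-1}b$ we get
$$\Big(\sum_ae(a)\psi(a)\Big)\Big(\sum_{b}\overline{\psi_0}(b)\,((b/u))\Big)=0 .$$
The second factor is the generalized Bernoulli number $B_{1,\overline{\psi_0}}$. For an odd primitive character it is a non-zero multiple of $L(1,\psi_0)$, which is non-zero by Dirichlet's theorem [Wa, Chapter 4]. So the first factor vanishes. ∎

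Let $\rho:\pi_1\to U(1)$ be a character whose twisted chain complex is acyclic. The absolute value $|\tau_\rho|$ of the Reidemeister torsion is invariant under diffeomorphisms, and is multiplicative for filtrations with acyclic quotients [Mi]. We normalize it so that a circle with holonomy $\zeta\neq1$ has $|\tau_\rho|=|\zeta-1|$.

**Lemma 5.** *For every non-trivial character $\rho$, the twisted chain complex of $M$ is acyclic, and*
$$|\tau_\rho(M)|=\prod_F\big|\rho([\gamma_F])-1\big| .$$

*Proof.* Choose $X\in\mathfrak t$ outside all the subspaces spanned by $R$ and at most $n-1$ of the $\nu_i$. Let $X_M$ be the corresponding vector field, and put $\varphi=\alpha(X_M)$.

Since $d\varphi=-\iota_{X_M}d\alpha$, a point is critical exactly when $X$ lies in the span of $R$ and the Lie algebra of its stabilizer. So the critical set is $\bigcup_F\gamma_F$.

At $\gamma_F$, write $X=aR+\sum_{\nu_i\in F}c_i\nu_i$. All $c_i$ are non-zero by the choice of $X$. The Hessian of $\varphi$ on $\xi_x\cong\mathbb C^n$ is a positive multiple of $\sum c_i|z_i|^2$. Hence $\varphi$ is Morse–Bott, and its negative bundles are complex, so they are trivial and of even rank.

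Thus $M$ is built by attaching one round handle $S^1\times D^{2k}\times D^{2n-2k}$ for each $F$, with $k$ depending on $F$. The relative twisted chain complex of this handle is $\mathbb C\to\mathbb C$, in degrees $2k+1$ and $2k$. Its differential is multiplication by $\rho([\gamma_F])-1$, up to a factor of modulus one. This is non-zero because $[\gamma_F]$ generates $\pi_1$. Multiplicativity gives the formula, with all exponents equal because all the indices $2k$ are even. ∎

We now use *Franz's independence lemma* ([Fr]; see [Mi, §12]). It says that integers $b_j$, indexed by $j\in(\mathbb Z/p)^\times$, must all vanish if
$$b_j=b_{-j},\qquad\sum_j b_j=0,\qquad \prod_j(\zeta^j-1)^{b_j}=1\ \text{ for every $p$-th root of unity }\zeta\ne1 .$$

Let $f$ be a contactomorphism, and put $b_j=e(j^{-1})+e(-j^{-1})$. The first condition is clear, and the second holds because $r=r'$. For the third, let $\rho(1)=\zeta$. Since $f$ is a diffeomorphism, Lemma 5 gives
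$$\prod_j(\zeta^j-1)^{b_j}=\prod_j|\zeta^j-1|^{2e(j^{-1})}=\frac{|\tau_\rho(M)|^2}{|\tau_\rho(M')|^2}=1 .$$
So $e$ is odd. By Lemma 4 it is also even. Hence $e=0$, which proves Theorem A. ∎

By (1), the bijection of Theorem A satisfies
$$w_{F'}\circ f_*=w_F\quad\text{as characters of }\pi_1(M).\tag{5}$$

## 5. Proof of Theorem B

Clearly (3) implies (1). Lifting to the symplectization shows that (1) implies (2). Assume (2).

It suffices to show that $g$ and $\vartheta(g)$ have the same eigenvalues, with multiplicity, for every $g\in G$. Indeed, the inclusion of $G$ and the homomorphism $\vartheta$ are then unitary representations with the same character, so they are unitarily equivalent.

We may therefore assume that $G=\langle g\rangle$ is cyclic of order $p\geq2$. After diagonalizing, $g$ has entries $e^{2\pi i\ell_j/p}$ and $\vartheta(g)$ has entries $e^{2\pi i\ell'_j/p}$. The quotients $L$ and $L'$ of the sphere are $\mathbb Q$-Gorenstein toric. For $L$ we have
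$$N_0=\mathbb Z^{n+1},\qquad N=N_0+\mathbb Z\cdot\tfrac1p(\ell_0,\dots,\ell_n).$$
The $\nu_i$ are the standard basis vectors and the $w_F$ are the coordinate functions. So, with $g$ as generator, the $a_F$ are the $\ell_j$. The same holds for $L'$ with the generator $\vartheta(g)$. We must show that $e=0$.

Use the given symplectomorphism to identify the symplectizations of $L$ and $L'$ with one manifold $Y$. It carries two Liouville forms $\lambda$ and $\lambda'$ with $d\lambda=d\lambda'$. The identification respects the two ends, because only the end at the origin has a neighbourhood of finite volume.

Choose four disjoint hypersurfaces $L_1,L_1',L_2,L_2'$, each further out than the previous one. Here the $L_i$ are quotients of round spheres in the first description of $Y$, and the $L_i'$ are quotients of round spheres in the second. Let $W_1,W_2,W_3$ be the compact regions between consecutive hypersurfaces.

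Since $H^1(Y;\mathbb R)=0$, we have $\lambda'=\lambda+d\phi$ for some function $\phi$. Let $\beta$ be a function equal to $0$ near $L_1\cup L_2$ and to $1$ near $L_1'\cup L_2'$. The primitive $\lambda+d(\beta\phi)$ makes each $W_i$ an exact cobordism.

Linear interpolation of primitives, which is constant near the boundary, deforms $W_1\cup W_2$ and $W_2\cup W_3$ to trivial cobordisms. So $\Phi_{W_1}\Phi_{W_2}$ and $\Phi_{W_2}\Phi_{W_3}$ are isomorphisms, and therefore $\Phi_{W_2}$ is an isomorphism.

The complement of $W_2$ in $Y$ consists of two half-infinite collars, so $Y$ deformation retracts onto $W_2$. The inclusions of $L_1'$ and $L_2$ into $Y$ are homotopy equivalences, hence so are their inclusions into $W_2$. Thus $W_2$ is an equivalence, and it identifies $g$ with $\vartheta(g)$. By Lemma 4, $e$ is even.

Now cap off the universal cover of $W_2$ with two linear discs. The result is a homotopy sphere with a smooth $\mathbb Z/p$-action that has two fixed points and is free elsewhere. By the theorem of Atiyah–Bott and Milnor ([AB, Theorem 7.27], [Mi, §12]), the two real tangent representations of such an action are isomorphic. This says that the $\ell_j$ and the $\ell'_j$ agree modulo $p$ up to order and signs. So $e$ is odd. Hence $e=0$, which proves (3).

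For the last assertion, lift a contactomorphism of the quotients to a contactomorphism $\tilde f$ of the sphere. It is $\vartheta$-equivariant for some $\vartheta$. Choose $U\in U(n+1)$ as in (3). Then $\tilde f$ and $U$ are $\vartheta$-equivariant maps of degree one. The only obstruction to an equivariant homotopy between them lies in $H^{2n+1}(S^{2n+1}/G;\mathbb Z)=\mathbb Z$. Multiplied by $|G|$, it is the difference of the degrees, so it vanishes. ∎

## 6. Generic rigidity

### Proof of Theorem C

Let $f:M\to M'$ be a contactomorphism with $M'$ toric. Then $M'$ is $\mathbb Q$-Gorenstein, and $V'=V$ by Proposition 3. Fix a bijection $F\mapsto F'$ satisfying (5). Put $E=\ker h$ and $E'=\ker h'$, and denote restriction to these subspaces by a bar.

**Step 1: the $\bar w_F$ and the $\bar w_{F'}$ satisfy the same linear relations.**

Choose $n+1$ linearly independent normals $\nu_i'$ of $M'$, and form the $(n+1)\times r$ matrix $\big(w_{F'}(\nu_i')\big)$. It has rank $n+1$, since the $w_{F'}$ span the edges of the moment cone. Its kernel $\Lambda'$ is the space of linear relations among the $w_{F'}$.

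The entries are non-negative integers, and by (2) each row has sum $V$. So every maximal minor has absolute value at most $V^{n+1}$. By Cramer's rule, $\Lambda'$ is spanned by integer vectors $(t_F)$ with all $|t_F|\le V^{n+1}$.

For such a vector put $\chi=\sum t_Fw_F\in N_0^*$. By (5), $\chi$ is trivial on $\pi_1(M)$, so $\chi\in N^*$. By (2),
$$|\chi(\nu_i)|\le V^{n+1}\sum_Fw_F(\nu_i)=V^{n+2}.$$
Condition $(*)$ now gives $\sum t_F\bar w_F=0$.

By (2), the relations among the $\bar w_{F'}$ are spanned by $\Lambda'$ and $(1,\dots,1)$. Also $\sum\bar w_F=0$. So every relation among the $\bar w_{F'}$ holds among the $\bar w_F$. Both spaces of relations have dimension $r-n$, so they coincide. Hence there is a linear isomorphism $B:E\to E'$ with $\bar w_{F'}\circ B=\bar w_F$ for all $F$.

**Step 2: $D$ and $D'$ are affinely equivalent.**

We claim that there is an affine isomorphism $D\to D'$ sending each $F$ to $F'$. This is clear for $n=1$, so let $n\ge2$. Translate $D$ into $E$ and $D'$ into $E'$.

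Define the *area covector* of a facet of a polytope as the differential of the volume of the pyramid over that facet, viewed as a function of an apex in the polytope. In Euclidean terms it is $1/n$ times the area of the facet times its inward unit normal. By Minkowski's uniqueness theorem [Sc, §8.1], a full-dimensional convex polytope is determined up to translation by its area covectors.

The area covectors of $D$ are $\bar w_F/n!$, and those of $D'$ are $\bar w_{F'}/n!$. By Step 1, those of $B^{-1}(D')$ are $\delta\,\bar w_F/n!$ for a single constant $\delta>0$. Dilating $B^{-1}(D')$ by $\delta^{-1/(n-1)}$ therefore produces a translate of $D$. This proves the claim.

The affine map extends to a linear isomorphism $A:\mathfrak t\to\mathfrak t'$ that carries the $\nu_i$ bijectively to the $\nu_i'$. Hence $A(N_0)=N_0'$, $h'\circ A=h$ and $w_{F'}\circ A=w_F$. The universal covers are the toric contact manifolds with these normals and with lattices $N_0$ and $N_0'$. By Lerman's classification [L1] they are isomorphic.

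**Step 3: $A(N)=N'$ if $\gcd(p,\kappa)=1$.**

Let $v\in N$ represent a generator $c$ of $\pi_1(M)$, and let $v'\in N'$ represent $f_*c$. Put $y=v-A^{-1}v'$. Then $py\in N_0$.

By (5), every $w_F(y)$ is an integer. By Proposition 3, so is $h(y)$. Hence $\kappa y\in N_0$. Since $\gcd(p,\kappa)=1$, we get $y\in N_0$. Thus $A(N)=N'$, and $M\cong M'$ as toric contact manifolds by [L1].

It remains to check that $\kappa=1$ when $n\le2$. Note that $\kappa$ is the index of the span of the $\bar w_F$ in $(N_0\cap E)^*$. Each $\bar w_F$ is primitive, because $N_0=\mathbb Z\nu\oplus(N_0\cap E)$ for a vertex $\nu$ of $F$. This settles $n=1$. For $n=2$, the edge vectors of the polygon $D$ are primitive and generate $N_0\cap E$. The determinant pairing identifies them, up to sign, with the $\bar w_F$. So the $\bar w_F$ generate the dual lattice. ∎

### Proof of the Corollary

Here $\widetilde T=\mathfrak t/N_0$. Let $S$ be the set of $\chi\in N_0^*\setminus\mathbb Rh$ with $\max_i|\chi(\nu_i)|\le V^{n+2}$. This set is finite, and by (2) it contains every $w_F$.

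By enlarging $K$ we may discard finitely many primes. So assume that $p\nmid\kappa$, and that each $\chi\in S$ is linearly independent of $h$ modulo $p$.

Subgroups $\Gamma$ of order $p$ correspond to lines in $N_0/pN_0$. Each $\chi\in S$ vanishes on a proportion less than $1/p$ of all lines, and also of the lines in the kernel of $h$. So, outside a proportion at most $|S|/p$, no $\chi\in S$ is trivial on $\Gamma$.

Such a $\Gamma$ acts freely, because every stabilizer lies in the kernel of some $w_F$. The quotient $\widetilde M/\Gamma$ is toric, with the same normals and the same $V$ and $\kappa$. Its lattice $N^*$ consists of the characters trivial on $\Gamma$. So $(*)$ holds, and Theorem C applies. ∎

## 7. Proof of Theorem D

**Part (1).** Let $G=\mathbb Z/15=G_3\times G_5$, where $G_q$ is the subgroup of order $q$. Let $H=\{1,2,4,8\}$. This is a subgroup of index two of $(\mathbb Z/15)^\times$, and its other coset is $-H$.

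Let $U$ be the sum of $2m$ copies of the representation $\mathbb C^4$ with weights $H$, and let $L=S(U)/G$. For $0\le j\le m$, let $J_j$ be the complex structure on $U$ obtained by reversing the standard one on $j$ of the copies. It defines a standard contact structure $\xi_j$ on $L$, whose weights are $2m-j$ copies of $H$ and $j$ copies of $-H$.

The weights sum to $0$ modulo $15$, so $\xi_j$ is Gorenstein. Multiplication by a unit either preserves or swaps $H$ and $-H$. By Theorem B, the unordered pair $\{j,2m-j\}$ is therefore a contact invariant, and no two of the $\xi_j$ are contactomorphic.

Modulo $3$ the list $H$ is $(1,2,1,2)$, and modulo $5$ it is $(1,2,4,3)$. Both multisets are invariant under negation. So for $q=3,5$, the structures $J_0$ and $J_j$ are conjugate by an orthogonal map commuting with $G_q$. The centralizer of $G_q$ in $O(U)$ is a product of unitary groups, because $q$ is odd and $U$ has no non-zero fixed vector. In particular it is connected.

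Hence $J_0$ and $J_j$ are joined by a path of $G_q$-invariant orthogonal complex structures. By Gray's theorem, $\xi_0$ and $\xi_j$ become isotopic on $S(U)/G_3$, on $S(U)/G_5$ and on $S(U)$. These are all the non-trivial connected covers of $L$.

An almost contact structure on $L$ is, up to homotopy, an orthogonal complex structure on $TL\oplus\mathbb R=S(U)\times_GU$. The one defined by $\xi_j$ is $J_j$. Let $\mathcal J\cong SO(16m)/U(8m)$ be the component of the space of orthogonal complex structures on $U$ that contains all the $J_j$. It is simply connected. Each $J_j$ defines a section of the bundle
$$EG\times_G\mathcal J\longrightarrow BG=BG_3\times BG_5 .$$
It suffices to show that these sections are homotopic, since a homotopy can be pulled back to $L$.

The two invariant paths give homotopies from $J_0$ to $J_j$ over $BG_3$ and over $BG_5$. Over the base point they are homotopic relative to their endpoints, because $\pi_1(\mathcal J)=0$. After adjusting one of them we obtain a homotopy over $BG_3\vee BG_5$.

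The obstructions to extending it over $BG$ lie in
$$H^k\big(BG,\,BG_3\vee BG_5;\ \pi_k(\mathcal J)\big).$$
The coefficients are constant, since $G$ acts on $\mathcal J$ through the connected group $SO(16m)$. These groups vanish, because $BG_3\wedge BG_5$ has zero reduced integral homology by the Künneth theorem. This proves (1).

**Part (2).** For $p$ prime the criterion is proved in [AMM1].

Let $p=2q$ with $q$ an odd prime, and let $f$ be an orientation preserving diffeomorphism that preserves the total Chern class. Apply the prime case and Theorem B to the double covers. This shows that $f_*$ matches the weights on the subgroup $\mathbb Z/q$. On $\mathbb Z/2$ every weight is the non-trivial character, so $f_*$ matches the weights on $\mathbb Z/p$. The degree argument at the end of Section 5 shows that $f$ is homotopic to a map induced by a unitary transformation. The converse direction of the criterion is trivial.

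The total Chern class of $L_p(\ell_0,\dots,\ell_n)$ is the image of $\prod(1+\ell_ix)\in(\mathbb Z/p)[x]$, where $x$ generates $H^2$ [AMM1, Appendix A]. For each remaining $p$ we give a multiset of units, not invariant under negation, for which this polynomial is even.

* Suppose that $l^2\mid p$ for a prime $l$. Put $b=1+p/l$, and take $l$ copies of $1$ and $l$ copies of $-b$. Since $(1-bx)^l\equiv(1-x)^l \pmod p$, the polynomial is $(1-x^2)^l$. The weight $1$ occurs and $-1$ does not.
* Otherwise $p$ is squarefree with at least two odd prime factors. Write $p=p_1q$ with $q\ge5$ prime and $p_1\ge3$. In $\mathbb Z/p_1\times\mathbb Z/q$ take the weights $(1,1)$, $(1,-1)$, $(-1,2)$, $(-1,-2)$. The polynomial is even modulo $p_1$ and modulo $q$. Again $1$ occurs and $-1$ does not.

Take two copies of the multiset, so that the number of weights is even. Complex conjugation is then an orientation preserving diffeomorphism of the corresponding lens space. It sends $x$ to $-x$, so it preserves the total Chern class. It acts by $-1$ on $\pi_1$, so by Theorem B it is not homotopic to a (co-orientation preserving) contactomorphism. ∎
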